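\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Stable Recovery of Multivariate Exponential Sums\\
without Frequency Separation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A trigonometric polynomial with $M$ terms can be recovered stably from about
$M$ random samples. We ask how many samples are needed when the frequencies
are arbitrary points of a bounded set in $\R^d$, $d\ge2$, with no separation,
and the function is observed on a convex body. The answer depends on the shape
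of the body. Up to logarithmic factors it is $M$ for the cube and every other
polytope. For $d\ge3$ it is $M^{d-1}$ for the ball, and no convex body is
worse. At fixed accuracy the same bounds hold for the running time. In the
plane the worst case lies between $M^{4/3}$, which the disc requires, and
$M^{3/2}$.
\end{abstract}

\section{Introduction}

One of the basic results of compressed sensing says that a sparse
trigonometric polynomial is stably determined by a number of random samples
that is almost linear in its sparsity $M$. Cand\`es and Tao \cite{CT} and
Rudelson and Vershynin \cite{RV} proved this for samples on a grid. Rauhut
\cite{Ra} extended it to points drawn from the continuous distribution on a
cube. In all these works the frequencies are integers.

The frequencies met in imaging or array processing are real vectors, and they
may be arbitrarily close to each other. They can then no longer be identified
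from noisy data, but one may still try to recover the function on the set
where it is observed. This problem is known as Fourier interpolation without a
frequency gap \cite{CKPS}. It has been studied extensively on an interval. In
several variables, the near-linear bounds that we know of assume separation,
incoherence or a lattice structure.

In this article we determine the number of samples needed, up to logarithmic
factors, for polytopes in every dimension $d\ge2$ and for balls in every
dimension $d\ge3$. The linear scaling in $M$ survives on polytopes. It fails
on balls, even in the plane.

Our starting point is the restricted isometry estimate of \cite{RV,Ra}. Its
proof exploits sparsity mainly through a bound on the $\ell_1$-norm of the
coefficients. The coefficients of an exponential sum with close frequencies
obey no such bound. We show, however, that the body can be divided into cells
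on each of which the sum has a second expansion, with integer frequencies and
small $\ell_1$-norm. The geometry of the cells then dictates the number of
samples.

Section 2 reviews earlier results and states the problem. Sections 3 and 4
contain the upper and the lower bounds. The former are proved in Sections 5
and 6, the latter in Section 7. Section 8 lists what remains open.

\section{Prior Work and Problem Statement}

Let $d\ge2$, $M\ge2$ and $F\ge1$. We write $\Pi_M$ for the set of functions
\[
 f(x)=\sum_{k=1}^M a_ke^{i\xi_k\cdot x},\qquad a_k\in\C,\quad \xi_k\in\R^d,
\]
and $\Pi_M(F)$ for those with $|\xi_k|\le F$ for all $k$. They are observed on
a convex body $\Omega$. We assume $B\subset\Omega\subset dB$, where $B$ is the
Euclidean unit ball. By John's theorem this can be arranged by an affine map,
which changes only $F$. We write $|U|$ for the volume of $U$, $\|f\|_U$ for
the norm of $L^2(U)$, and $\|f\|=\|f\|_\Omega$.

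A recovery method evaluates $y=f+g$ at no more than $N$ points of $\Omega$ and
returns a function $f^\#$. It may be randomized and adaptive. We call it
\emph{$(\kappa,\eta)$-stable} if for every $f\in\Pi_M(F)$ and every square
integrable function $g$,
\begin{equation}\label{stable}
 \|f^\#-f\|\le\kappa\|g\|+\eta\|f\|
 \qquad\text{with probability at least }2/3 .
\end{equation}
The problem is to find the least $N$ for which such a method exists.

For an interval, Chen, Kane, Price and Song \cite{CKPS} gave the first method
with cost polynomial in $M$ and $\log F$. Ignoring logarithms, the number of
samples was reduced to $M^4$ in \cite{CP,SSWZ} and to $M^2$ by Cai, Chen, Shao
and Wang \cite{CCSW}; see \cite{CCSW2,Zh} for the subsequent efficient
algorithms. In several variables, Jin, Liu and Song \cite{JLS} achieve
near-linear cost on a cube when the frequencies are separated. Other results
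assume an incoherence condition \cite{CC} or frequencies on a lattice
\cite{SSWZ2}. Applying the univariate pointwise inequalities one coordinate at
a time does not give a near-linear bound, since it costs a factor $M$ for each
variable.

The argument of \cite{Ra} consists of symmetrization, an entropy estimate and
Talagrand's concentration inequality. We use it in the following later form,
due to Brugiapaglia, Dirksen, Jung and Rauhut \cite[Theorem 1.1]{BDJR}. No
orthogonality is required. (For flat orthogonal matrices one logarithm has
recently been removed in \cite{BIK}.)

\begin{theorem}\label{thm:l1}
Let $Z_1,\dots,Z_N$ be independent copies of a random vector $Z\in\C^D$ with
$\|Z\|_\infty\le1$. Let $s\ge2$ and $\delta,\epsilon\in(0,1/2]$, and assume
\[
 N\ge C\delta^{-2}s\big(\log^2(s/\delta)\log(eD)+\log(1/\epsilon)\big)
\]
with a suitable absolute constant $C$. Then with probability at least
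$1-\epsilon$,
\[
 \Big|\frac1N\sum_{\ell=1}^N|\langle c,Z_\ell\rangle|^2
 -\E|\langle c,Z\rangle|^2\Big|\le\delta
\]
for all $c$ with $\|c\|_1^2\le s$ and $\E|\langle c,Z\rangle|^2\le1$.
\end{theorem}

A second source is the theory of reproducing filters for shift-invariant
spaces, developed for denoising by Juditsky and Nemirovski \cite{JN} and
Ostrovskii \cite{Os}. Our local expansions come from such filters. The cells
are Macbeath regions, whose use in coverings goes back to \cite{ELR,BL}.

From now on $C$ denotes a constant that may change from line to line. It
depends only on $d$ and, in statements about polytopes, on the number of
facets.

\section{Random Sampling and Stable Recovery}

Put $K=(1+M^{-2})\Omega$ and let $|\cdot|_K$ be its Minkowski functional. For
$x$ in the interior of $K$ define
\begin{equation}\label{defs}
 A_x=(K-x)\cap(x-K),\quad h(x)=1-|x|_K,\quad
 m(x)=\min\{M,\,M^2h(x)\log M\}.
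\end{equation}
The set $x+A_x$ is the Macbeath region at $x$, and $h(x)$ is the depth of $x$.
The number $m(x)$ will act as a local sparsity. Let $\rho$ be the probability
density on $\Omega$ proportional to $m(x)/|A_x|$. We draw
$X=(x_1,\dots,x_N)$ independently from $\rho$ and set
\[
 \|u\|_X^2=\frac1N\sum_{\ell=1}^N\frac{|u(x_\ell)|^2}{\rho(x_\ell)} .
\]
Finally, let $\alpha=\max\{3/2,\,d-1\}$ and
\[
 S=\begin{cases}M\log^dM&\text{if $\Omega$ is a polytope},\\
 M^\alpha\log^2M&\text{for a general convex body}.\end{cases}
\]

\begin{theorem}\label{thm:rip}
Let $\delta,\epsilon\in(0,1/2]$ and assume
\begin{equation}\label{Ncond}
 N\ge C\delta^{-2}S\Big(\log^2\frac M\delta\,\log\frac{M+F}\delta
 +\log\frac1\epsilon\Big).
\end{equation}
Then with probability at least $1-\epsilon$,
\begin{equation}\label{rip}
 (1-\delta)\|f\|^2\le\|f\|_X^2\le(1+\delta)\|f\|^2
 \qquad\text{for all }f\in\Pi_M(F).
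\end{equation}
\end{theorem}

\begin{corollary}\label{cor:rec}
There is a $(6,0)$-stable method that uses $CS\log^2M\log(M+F)$ independent
random samples.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:rip} with $2M$, $\delta=1/2$ and $\epsilon=1/12$. Take
a sequence $f_n\in\Pi_M(F)$ along which $\|f_n-y\|_X$ tends to its infimum and
whose sample vectors converge. By \eqref{rip} it converges in $L^2(\Omega)$,
and its limit $f^\#$ satisfies
\[
 \|f^\#-f\|\le\sqrt2\lim_n\|f_n-f\|_X\le2\sqrt2\,\|g\|_X .
\]
Since $\E\|g\|_X^2=\|g\|^2$, we have $\|g\|_X\le2\|g\|$ with probability at
least $3/4$.
\end{proof}

The least squares problem in this proof is not convex. If a small relative
error is allowed, recovery can be made fast.

\begin{theorem}\label{thm:fast}
For $\eta\in(0,1/2]$ there is a $(C,\eta)$-stable method whose number of
samples and running time are at most
\[
 CM\log^C\frac{M+F}\eta\quad\text{on a polytope},\qquad
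 C\eta^{-C}M^\alpha\log^C(M+F)\quad\text{on any convex body}.
\]
\end{theorem}

\begin{remark}
(a) The bound $\|f^\#-f\|\le2\sqrt2\|g\|_X$ is uniform: one sampling set
serves all $f$ and $g$. Without noise, recovery is exact.

(b) In Theorem \ref{thm:fast}, time means operations in exact arithmetic. The
method uses a covering by parallelepipeds that depends only on $\Omega$, $M$
and $\eta$ and is regarded as precomputed. It returns one sparse trigonometric
polynomial for each of them, so its output is defined piecewise.
\end{remark}

\section{Lower Bounds}

The following bounds apply to all methods, including adaptive ones, and they
hold already for $F=1$.

\begin{theorem}\label{thm:lower}
Let $\kappa\ge1$. There is $c_0=c_0(d,\kappa)>0$ such that every
$(\kappa,1/2)$-stable method needs
\begin{itemize}
\item[(a)] $N\ge c_0M$ samples on every convex body,
\item[(b)] $N\ge c_0M^{d-1}$ samples on the ball,
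\item[(c)] $N\ge c_0M^{4/3}$ samples on the disc in $\R^2$.
\end{itemize}
\end{theorem}

Together with Corollary \ref{cor:rec} this gives our main conclusion.

\begin{corollary}
Fix $\kappa\ge6$ and $0\le\eta\le1/2$. Up to powers of $\log(M+F)$, the least
number of samples of a $(\kappa,\eta)$-stable method is $M$ on every polytope.
For $d\ge3$ it is $M^{d-1}$ on the ball, and this is the maximum over all
convex bodies. On the disc it lies between $M^{4/3}$ and $M^{3/2}$.
\end{corollary}

\section{Proof of Theorem \ref{thm:rip}}

\subsection{Local expansions}

We need the Tur\'an--Nazarov inequality \cite{Na}. There is an absolute
constant $C_1\ge1$ such that for every univariate sum $u$ of $M$ exponentials
with real frequencies, every interval $I$ and every $E\subset I$ of positive
measure,
\begin{equation}\label{turan}
 \sup_I|u|\le(C_1|I|/|E|)^{M-1}\sup_E|u| .
\end{equation}
The first lemma is a vector-valued form of the endpoint inequality of K\'os
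\cite{Ko} and Erd\'elyi \cite{Er}. The passage to an exponential weight also
appears in \cite{Er}.

\begin{lemma}\label{lem:trace}
Let $\mathcal H$ be a Hilbert space and let $W$ be spanned by $M$ functions
$t\mapsto e^{i\omega_kt}b_k$ with $\omega_k\in\R$, $b_k\in\mathcal H$. There
is an inner product on $W$ such that
$\|u\|_W^2\le2\int_0^1\|u(t)\|_{\mathcal H}^2\,dt$, and such that every
orthonormal basis $(u_l)$ satisfies $\sum_l\|u_l(0)\|_{\mathcal H}^2\le CM^2$.
\end{lemma}

\begin{proof}
Put $\lambda=(4C_1+2)M$ and
$\|u\|_W^2=\int_0^\infty\|u(t)\|_{\mathcal H}^2e^{-\lambda t}dt$. A scalar sum
$u$ satisfies $|u|^2\le2\int_0^1|u|^2$ on at least half of $[0,1]$. So
\eqref{turan} gives $|u(t)|^2\le2e^{4C_1Mt}\int_0^1|u|^2$ for $t\ge1$. Applying
this to each coordinate proves the first claim. Integration by parts gives
\[
 \|u_l(0)\|_{\mathcal H}^2=\lambda-2\operatorname{Re}\langle u_l',u_l\rangle_W .
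\]
Differentiation acts on $W$ with imaginary eigenvalues, so its trace is
imaginary. The sum over $l$ therefore equals $\lambda\dim W$.
\end{proof}

\begin{lemma}\label{lem:dil}
If $U$ is a convex body with $0$ in its interior, $f\in\Pi_M$ and $0\le t\le1$,
then $\|f\|_{(1+t)U}^2\le e^{CM^2t}\|f\|_U^2$.
\end{lemma}

\begin{proof}
For $\omega\in\partial U$ put $G(s)=\int_0^s|f(r\omega)|^2r^{d-1}dr$. Lemma
\ref{lem:trace} with $\mathcal H=\C$ and Cauchy--Schwarz give
$|f(s\omega)|^2\le CM^2\int_{s-1/2}^s|f(r\omega)|^2dr$. Thus $G'\le CM^2G$ on
$[1,2]$, and $G(1+t)\le e^{CM^2t}G(1)$. Now integrate over $\omega$ in polar
coordinates.
\end{proof}

Let $Q=[-1,1]^d$ and $\phi_\nu(x)=e^{i\pi\nu\cdot x/8}$ for $\nu\in\Z^d$. This
is the Fourier basis of $8Q$. An \emph{expansion} of $f$ is a sequence
$c\in\ell_1(\Z^d)$ such that $f=\sum_\nu c_\nu\phi_\nu$ on $4Q$.

\begin{lemma}\label{lem:exp}
Let $f\in\Pi_M$.
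\begin{itemize}
\item[(a)] For every integer $r\ge1$ there is an expansion with
$\|c\|_1^2\le CMr^d\|f\|_{6Q}^2$ whose $\ell_2$-norm, after deletion of at most
$CMr^d$ entries, is at most $2^{-r}\|f\|_{6Q}$.
\item[(b)] For every $v\in\R^d$ there is an expansion with
$\|c\|_1^2\le CM^2\int_0^1\|f\|_{6Q+tv}^2\,dt$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $V$ be the span of the exponentials occurring in $f$. It is translation
invariant.

(a) We use a continuous multivariate version of the filter in \cite{Os}. Let
$Q_r=r^{-1}Q$, let $(g_l)$ be an orthonormal basis of $V$ in $L^2(Q_r)$, and
define
\[
 Tu(x)=\frac1{|Q_r|}\int_{Q_r}\sum_l g_l(y)
 \int_{Q_r}\overline{g_l(z)}\,u(x+z-y)\,dz\,dy .
\]
For $u\in V$ the sum evaluates the function $u(x+\cdot-y)\in V$ at $y$. Hence
$Tu=u$. Moreover $T\phi_\nu=\Phi_\nu\phi_\nu$ with
$\Phi_\nu=|Q_r|^{-1}\sum_l|\int_{Q_r}\overline{g_l}\phi_\nu|^2$. Bessel's
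inequality and Parseval's identity give
\[
 0\le\Phi_\nu\le1,\qquad\sum_\nu\Phi_\nu\le(8r)^dM .
\]
Since $T^ru(x)$ depends only on the values of $u$ on $x+2Q$, we obtain the
expansion $c_\nu=\Phi_\nu^r\,b_\nu$, where $b$ is the sequence of Fourier
coefficients of $f\one_{6Q}$. We have $\|b\|_2\le\|f\|_{6Q}$, so the
$\ell_1$-bound follows from Cauchy--Schwarz. For the second claim delete the
entries with $\Phi_\nu>1/2$.

(b) Identify $u\in V$ with the function $t\mapsto u(\cdot+tv)\in L^2(Q)$ and
apply Lemma \ref{lem:trace}. Its orthonormal basis satisfies
$\int_Q\sum_l|u_l|^2\le CM^2$, so $\sum_l|u_l(y_0)|^2\le CM^2$ for some
$y_0\in Q$. Consequently
\[
 |u(y_0)|^2\le CM^2\int_0^1\!\int_Q|u(y+tv)|^2\,dy\,dt,\qquad u\in V .
\]
By the Riesz representation theorem there is $\psi\in L^2([0,1]\times Q)$ of
norm at most $CM$ with $u(y_0)=\int_0^1\int_Q\psi(t,y)u(y+tv)\,dy\,dt$ for all
$u\in V$. Taking $u=f(\cdot+x-y_0)$ gives
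\[
 f(x)=\int_0^1\!\int_Q\psi(t,y)f_t(x+y-y_0)\,dy\,dt,\qquad x\in4Q,
\]
where $f_t=f(\cdot+tv)\one_{6Q}$. The inner integral is a convolution supported
in $8Q$. By Cauchy--Schwarz and Parseval, its Fourier coefficients have
$\ell_1$-norm at most $\|\psi(t,\cdot)\|_Q\|f\|_{6Q+tv}$. Integrate in $t$ and
apply Cauchy--Schwarz once more.
\end{proof}

The bound $F$ on the frequencies is needed only to make the expansions finite.

\begin{lemma}\label{lem:trunc}
Let $c$ be an expansion of $f\in\Pi_M(F)$ and let $\eta\in(0,1/2]$. There are
$\beta_\nu\in[0,1]$, vanishing for $|\nu|_\infty>((M+F)/\eta)^C$, such that
\[
 \sup_{3Q}\Big|f-\sum_\nu\beta_\nu c_\nu\phi_\nu\Big|
 \le\eta\,(\|c\|_1+\|f\|_{6Q}).
\]
\end{lemma}

\begin{proof}
Equip $V$ with the norm of $L^2(6Q)$. Lemma \ref{lem:dil} gives
$\|u(\cdot+te_i)\|_{6Q}^2\le e^{CM^2|t|}\|u\|_{6Q}^2$ for $|t|\le1$.
Differentiating at $t=0$ from both sides shows that
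$\|\partial_i+\partial_i^*\|\le CM^2$ on $V$. Choose an orthonormal basis in
which $\partial_i$ is upper triangular. Its diagonal entries have modulus at
most $F$, and its entries above the diagonal are those of
$\partial_i+\partial_i^*$. Hence $\|\partial_i\|\le F+CM^3$. Lemma
\ref{lem:exp}(a), applied to $\partial_if$, now yields
$\sup_{4Q}|\nabla f|\le(M+F)^C\|f\|_{6Q}$.

Let $\tilde f=\sum c_\nu\phi_\nu$ and $x\in3Q$. Treating $y\in Q$ and
$y\notin Q$ separately, we get
\[
 |\tilde f(x-y)-\tilde f(x)|\le(M+F)^C(\|c\|_1+\|f\|_{6Q})\,|y| .
\]
The product Fej\'er kernel of order $q$ has first absolute moment at most
$Cq^{-1/2}$. So the Fej\'er mean of $\tilde f$ of order $((M+F)/\eta)^C$ has
the required property.
\end{proof}

\subsection{The cells}\label{sec:cells}

In this subsection $K$ is any convex body with $B\subset K\subset2dB$. We put
$K_0=(1+M^{-2})^{-1}K$ and keep the notation \eqref{defs}. Note that
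$h(x)B\subset A_x$, and that $h\ge M^{-2}/2$ and $m\ge1/3$ on $K_0$.

If $y=x+tv$ with $v\in A_x$ and $0\le t<1$, then
\begin{equation}\label{slow}
 (1-t)A_x\subset A_y\subset(1+t)A_x,\qquad
 (1-t)h(x)\le h(y)\le(1+t)h(x).
\end{equation}
Indeed, $y+(1-t)A_x\subset x+A_x\subset K$, and for $w\in A_y$ we have
\[
 x+\frac w{1+t}=\frac{(y+w)+t(x-v)}{1+t}\in K .
\]
The bounds on $h$ hold because $h$ is concave and nonnegative on the segment
$[x-v,x+v]$.

Estimates of the following kind are known in convex geometry
\cite{AFM,BL,Th}. We include a short proof.

\begin{lemma}\label{lem:vol}
For $0<t\le1$ we have $\int_{\{t/2<h\le t\}}|A_x|^{-1}dx\le Ct^{-(d-1)/2}$. If
$K$ is a polytope, then $\int_{\{h\ge t\}}|A_x|^{-1}dx\le C\log^d(2/t)$.
Consequently
\begin{equation}\label{mass}
 \int_{\{h\ge M^{-2}/4\}}\frac{m(x)}{|A_x|}\,dx\le CS .
\end{equation}
\end{lemma}

\begin{proof}
We use the universal barrier of Nesterov and Nemirovskii \cite[Chapter 2]{NN}.
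It is a smooth function $\varphi$ on the interior of $K$ with positive definite
Hessian such that
\[
 \{v:\langle\varphi''(x)v,v\rangle\le1\}\subset A_x,\qquad
 \langle\varphi'(x),y-x\rangle\le C\quad(y\in K).
\]
Hence $|A_x|^{-1}\le C\sqrt{\det\varphi''(x)}$ and $|\varphi'(x)|\le C/h(x)$.
Since $\varphi'$ is injective, the integral of $\det\varphi''$ over the shell
$\{t/2<h\le t\}$ is at most $Ct^{-d}$. The shell has volume at most $Ct$, and
Cauchy--Schwarz gives the first claim.

For a polytope write $K=\{\ell_i\ge0\text{ for all }i\}$ with
$\ell_i(x)=1-n_i\cdot x$. Then $h\le\ell_i\le1+2d$ on $K$. With
$H=\sum_in_in_i^T/\ell_i(x)^2$, the ellipsoid $\{\langle Hv,v\rangle\le1\}$
lies in $A_x$. The Cauchy--Binet formula gives
\[
 |A_x|^{-1}\le C\sqrt{\det H}\le
 C\sum_{|I|=d}\frac{|\det(n_i)_{i\in I}|}{\prod_{i\in I}\ell_i(x)} .
\]
Integrating each nonzero term in the coordinates $(\ell_i)_{i\in I}$ proves the
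second claim. As $m\le M$, it also proves \eqref{mass} for polytopes.

In general there are $C\log M$ dyadic shells in \eqref{mass}, and each
contributes at most $Ct^{-(d-1)/2}\min\{M,M^2t\log M\}$. For $d=2$, bounding
the minimum by the geometric mean gives $CM^{3/2}\log M$. For $d\ge3$, the
second entry and $t\ge M^{-2}/4$ give $CM^{d-1}\log M$.
\end{proof}

Let $a=1/(72d)$. Choose a maximal family $z_1,\dots,z_J\in K_0$ for which the
sets $z_j+aA_{z_j}$ are disjoint. Write $A_j,h_j,m_j$ for the values at $z_j$.
By Auerbach's lemma there are symmetric parallelepipeds $P_j$ with
$3aA_j\subset P_j\subset A_j/24$. Put $U_j=z_j+12P_j\subset z_j+A_j/2$. These
sets have three properties.

\begin{itemize}
\item[(i)] \emph{The cells $z_j+P_j$ cover $K_0$.} For $y\in K_0$, the set
$y+aA_y$ meets some $z_j+aA_j$. Applying \eqref{slow} at a common point gives
$A_y\subset2A_j$, so $y\in z_j+3aA_j$.
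\item[(ii)] \emph{No point lies in more than $C$ of the sets $U_j$.} If
$y\in U_j$, then by \eqref{slow} the set $z_j+aA_j$ lies in $y+2A_y$ and has
volume at least $(2a/3)^d|A_y|$. These sets are disjoint.
\item[(iii)] \emph{We have $J\le3\sum_jm_j\le CS$, and $J\le C\log^dM$ for
polytopes.} By \eqref{slow}, the functions $h$, $m$ and $|A_x|$ are comparable
on $U_j$ to $h_j$, $m_j$ and $|P_j|$, and $h\ge M^{-2}/4$ there. Integrate over
the disjoint sets $z_j+aA_j$ and use Lemma \ref{lem:vol}.
\end{itemize}

By \emph{local coordinates} we mean affine coordinates in which $z_j+P_j$
becomes $Q$. They change $F$ by at most a constant factor. Let $\phi_{j,\nu}$
be the function that equals $\phi_\nu$ in these coordinates.

\begin{lemma}\label{lem:cell}
For $f\in\Pi_M(F)$ put
\[
 E_j=\|f\|_{U_j}^2+\frac1{h_j\log M}\int_{1/2}^1\|f\|_{sU_j}^2\,ds .
\]
Then $\sum_jE_j\le C\|f\|_K^2$. For every $j$ and $\eta\in(0,1/2]$ there is
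$p=\sum c_\nu\phi_{j,\nu}$, with $|\nu|_\infty\le((M+F)/\eta)^C$, such that
\begin{equation}\label{local}
 \|c\|_1^2\le C\frac{m_jE_j}{|P_j|},\qquad
 \sup_{z_j+3P_j}|f-p|^2\le\eta^2\frac{E_j}{|P_j|} .
\end{equation}
\end{lemma}

\begin{proof}
By (ii) the first terms add up to at most $C\|f\|_K^2$. For the second terms
note that $sU_j\subset K$ and $h(x/s)=(s-|x|_K)/s$. By (ii) and \eqref{slow},
for every $x\in K$,
\[
 \int_{1/2}^1\sum_j\frac{\one_{U_j}(x/s)}{h_j}\,ds
 \le C\int_{1/2}^1\frac{\one\{h(x/s)\ge M^{-2}/4\}}{h(x/s)}\,ds\le C\log M .
\]
This proves the first claim.

In local coordinates, Lemma \ref{lem:exp}(a) with $r=1$ gives an expansion
with $\|c\|_1^2\le CME_j/|P_j|$. Next apply part (b) with the vector that
corresponds to $-z_j/2$. Since $sz_j+6P_j\subset sU_j$ for $s\ge1/2$, it gives
an expansion with $\|c\|_1^2\le CM^2h_j(\log M)E_j/|P_j|$. Take the better of
the two and truncate it by Lemma \ref{lem:trunc}, with $\eta/(CM)$ in place of
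$\eta$.
\end{proof}

\subsection{Concentration on each cell}

Take $K=(1+M^{-2})\Omega$, so that $K_0=\Omega$. Partition $\Omega$ into
measurable sets $\Omega_j\subset z_j+P_j$. By \eqref{slow} and \eqref{mass},
\[
 \rho\ge\rho_j:=\frac{m_j}{CS|P_j|}\qquad\text{on }\Omega_j .
\]
Use Lemma \ref{lem:cell} with $\eta=\delta/(C\sqrt S)$. Then \eqref{local}
implies
\begin{equation}\label{local2}
 \|c\|_1^2\le CS\rho_jE_j,\qquad
 |f-p|^2\le\delta^2E_j\,\rho\quad\text{on }\Omega_j .
\end{equation}
For $x$ drawn from $\rho$, consider the random vector
\[
 Z^{(j)}=\one_{\Omega_j}(x)\sqrt{\rho_j/\rho(x)}\,
 \big(\overline{\phi_{j,\nu}(x)}\big)_{|\nu|_\infty\le((M+F)/\eta)^C} .
\]
It does not depend on $f$. Its entries are bounded by $1$, and the logarithm of
its dimension is at most $C\log((M+F)/\delta)$. Apply Theorem \ref{thm:l1} to
each $Z^{(j)}$, with $s=CS$ and failure probability $\epsilon/J$. Since
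$\log J\le C\log M$, condition \eqref{Ncond} suffices. With probability at
least $1-\epsilon$ the conclusion holds for all $j$.

Fix such an outcome and let $0\ne f\in\Pi_M(F)$. By \eqref{local2}, both
$\|f-p\|_{\Omega_j}$ and $\|(f-p)\one_{\Omega_j}\|_X$ are at most
$\delta\sqrt{E_j}$. In particular $\|p\|_{\Omega_j}^2\le4E_j$. The vector
$c/(2\sqrt{\rho_jE_j})$ is therefore admissible in Theorem \ref{thm:l1}, which
gives
$\big|\|p\one_{\Omega_j}\|_X^2-\|p\|_{\Omega_j}^2\big|\le4\delta E_j$. By the
triangle inequality,
\[
 \big|\|f\one_{\Omega_j}\|_X^2-\|f\|_{\Omega_j}^2\big|\le C\delta E_j .
\]
Lemmas \ref{lem:cell} and \ref{lem:dil} give
$\sum_jE_j\le C\|f\|_K^2\le C\|f\|^2$. Summing over $j$ and replacing $\delta$
by $\delta/C$ proves the theorem. \qed

\section{Proof of Theorem \ref{thm:fast}}

We run the sparse Fourier transform of Hassanieh, Indyk, Katabi and Price
\cite{HIKP} on each cell. A hat denotes the unitary discrete Fourier transform.

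\begin{theorem}[\cite{HIKP}]\label{thm:sfft}
Let $n$ be a power of two, $s\le n/2$ and $\gamma\in(0,1/2]$. Given access to
the entries of $z\in\C^n$, a randomized algorithm computes in time
$O(s\log n\log(n/\gamma))$ a vector $b$ such that, with probability at least
$2/3$,
\[
 \|b-\hat z\|_2\le C\min_{b'\ s\text{-sparse}}\|b'-\hat z\|_2+\gamma\|\hat z\|_2 .
\]
\end{theorem}

Carry out the construction of Section \ref{sec:cells} with $K=\Omega$ and with
$M'=\lceil M/\eta\rceil$ in place of $M$. Lemma \ref{lem:dil} gives
$\|f\|_{K\setminus K_0}\le C\eta\|f\|$, so we may return $0$ outside $K_0$. Fix
a cell and work in its local coordinates. Put $\mu_j=(E_j/|P_j|)^{1/2}$ and
$r=\lceil C\log(M/\eta)\rceil$.

\emph{Sparse approximation.} There is a trigonometric polynomial $p$ of degree
at most $((M+F)/\eta)^C$, with at most $s_j$ terms, such that
\begin{equation}\label{sparse}
 \|f-p\|_{3Q}+2^{-r}\|p\|_{8Q}\le C\eta\mu_j .
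\end{equation}
For polytopes we take $s_j=CMr^d$, by Lemmas \ref{lem:exp}(a) and
\ref{lem:trunc}. In general we keep the $s_j=\lceil m_j/\eta^2\rceil$ largest
coefficients in Lemma \ref{lem:cell}. The others have $\ell_2$-norm at most
$\|c\|_1/\sqrt{s_j}\le C\eta\mu_j$. In both cases
$\|p\|_{8Q}\le C\sqrt{M'r^d}\,\mu_j$, which controls the second term in
\eqref{sparse}. By (iii), $\sum_js_j$ is at most $CM\log^{2d}(M/\eta)$ in the
first case and $C\eta^{-C}M^\alpha\log^2M$ in the second.

\emph{A window.} Let $w_1(t)$ be the probability that at least $80\%$ of $Cr$
independent trials succeed, when each succeeds with probability
$\cos^2(\pi t/16)$. Put $w(x)=\prod_iw_1(x_i)$. This is a trigonometric
polynomial of degree $Cr$ with values in $[0,1]$. By Hoeffding's inequality,
$w\ge1-2^{-r}$ on $Q$ and $w\le2^{-r}$ on $8Q\setminus3Q$. We can evaluate
$Y=wy\one_{3Q}$, and
\[
 \|Y-wp\|_{8Q}\le\Delta_j:=\|g\|_{3Q}+C\eta\mu_j .
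\]
The polynomial $wp$ has at most $Cr^ds_j$ terms.

\emph{Reduction to one variable.} We use the Kronecker substitution. Let
$q\le((M+F)/\eta)^C$ be a power of two exceeding twice the bounds on the
degree and on the number of terms of $wp$. Choose $u$ uniformly in $8Q$ and
consider the points
\[
 u+16\,l\,q^{-d}(1,q,\dots,q^{d-1})\pmod{16},\qquad 0\le l<q^d .
\]
On them $\phi_\nu$ equals $\phi_\nu(u)$ times the character of $\Z/q^d\Z$ with
frequency $\nu_1+q\nu_2+\dots+q^{d-1}\nu_d$. This correspondence is bijective
for $\nu\in[-q/2,q/2)^d$. Each point is uniformly distributed, so with
probability $0.95$ the mean square of $Y-wp$ over the points is at most
$C\Delta_j^2$. Apply Theorem \ref{thm:sfft} to the values of $Y$, with
$\gamma=2^{-r}$. With probability at least $0.6$ it yields a polynomial
$\tilde p$ with $\|\tilde p-wp\|_{8Q}\le C\Delta_j$.

Repeat this $C\log(2J)$ times and keep the output whose median distance to the
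others is smallest. With probability at least $1-1/(3J)$ a majority of the runs
succeed, and then the selected output obeys the same bound with $3C$ in place
of $C$. In that case $\|\tilde p-f\|_Q\le C\Delta_j$.

Partition $K_0$ into subsets of the cells and let $f^\#=\tilde p$ on each. With
probability at least $2/3$, by (ii) and Lemma \ref{lem:cell},
\[
 \|f^\#-f\|^2\le C\eta^2\|f\|^2+C\sum_j|P_j|\Delta_j^2
 \le C\|g\|^2+C\eta^2\|f\|^2 .
\]
The total cost is $\sum_js_j$ times a power of $\log((M+F)/\eta)$. \qed

\section{Proofs for the Lower Bounds}

Put $\varepsilon=1/(8\kappa)$. We say that $f\ne0$ is \emph{concentrated} on
$D\subset\Omega$ if $\|f\|_{\Omega\setminus D}\le\varepsilon\|f\|$.

\begin{lemma}\label{lem:needle}
Suppose that $f_1,\dots,f_J$ lie in the $L^2(\Omega)$-closure of $\Pi_M(1)$ and
are concentrated on disjoint sets $D_1,\dots,D_J$. Then every
$(\kappa,1/2)$-stable method has $N\ge J/3$.
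\end{lemma}

\begin{proof}
After doubling $\varepsilon$ we may assume $f_j\in\Pi_M(1)$. On the input $y=0$
the method returns $0$ with probability at least $2/3$. On the input
$y=f_j\one_{D_j}$ it returns $0$ with probability at most $1/3$, because the
right side of \eqref{stable} is at most $\frac34\|f_j\|$. With the same random
choices, the two runs agree unless the first one samples $D_j$. So the first
run samples each $D_j$ with probability at least $1/3$.
\end{proof}

Every stable method needs at least one sample, so we may assume below that $M$
is large in terms of $d$ and $\kappa$.

\subsection{Proof of Theorem \ref{thm:lower}(a) and (b)}

A polynomial of degree less than $M$ in $t=\omega\cdot x$ is a limit of
elements of $\Pi_M(1)$: replace $t$ by $(e^{irt}-1)/(ir)$ and let $r\to0$. Put
$n=\lfloor M/d\rfloor$ and
\[
 \Psi(\theta)=\Big(\frac{\sin(n\theta/2)}{n\sin(\theta/2)}\Big)^{2d}.
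\]
This even trigonometric polynomial has degree less than $M$. It is at least
$1/C$ for $|\theta|\le1/n$ and at most $(\pi/(n|\theta|))^{2d}$ for
$|\theta|\le\pi$.

For (a), write $x_1=d\cos\theta$ and let $|d\cos\theta_0|\le1/2$, with
$\theta,\theta_0\in[0,\pi]$. Then $\Psi(\theta-\theta_0)+\Psi(\theta+\theta_0)$
is a polynomial in $x_1$. Volume on $\Omega$ has a density in $\theta$ that is
bounded above, and bounded below near $\theta_0$. So the polynomial is
concentrated on the slab $|\theta-\theta_0|<R/n$ for some $R=R(d,\kappa)$.
There are at least $n/(CR)$ disjoint slabs of this kind.

For (b), let $|\omega|=1$ and write $\omega\cdot x=\cos\theta$. Volume on the
ball has density proportional to $\sin^d\theta$. The squared norm of
$\Psi(\theta)$ is thus at least $n^{-d-1}/C$, while the region $\theta\ge R/n$
contributes at most $CR^{1-3d}n^{-d-1}$. For a suitable $R=R(d,\kappa)$ the
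function is concentrated on the cap $\theta<R/n$. There are at least
$(n/R)^{d-1}/C$ disjoint caps of this size. In both cases Lemma
\ref{lem:needle} applies. \qed

\subsection{Proof of Theorem \ref{thm:lower}(c)}

We shall concentrate a function on a set of diameter about $1/M$, placed
anywhere in a boundary layer of width about $M^{-2/3}$. The first step shows
that frequencies on a complex curve can be imitated by real ones.

\begin{lemma}\label{lem:curve}
Let $\gamma$ be holomorphic near $0\in\C$, with values in $\C^2$ and
$\gamma(0)=0$. Write $e^{i\gamma(w)\cdot x}=\sum_pH_p(x)w^p$. Every linear
combination of $H_0,\dots,H_{n-1}$ is a locally uniform limit of elements of
$\Pi_{2n}$ whose frequencies tend to $0$.
\end{lemma}

\begin{proof}
The vector $\xi(w)=\gamma(w)+\overline{\gamma(w)}$ is real, and
$e^{i\xi(w)\cdot x}=\sum_{p,q}H_p(x)\tilde H_q(x)w^p\bar w^q$ with
$\tilde H_0=1$. Averaging over the $2n$-th roots of unity $\zeta$ gives
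\[
 \frac{r^{-j}}{2n}\sum_\zeta\zeta^{-j}e^{i\xi(r\zeta)\cdot x}
 =\sum_{p-q\equiv j\ (\mathrm{mod}\ 2n)}r^{p+q-j}H_p(x)\tilde H_q(x).
\]
If $0\le j<n$, every pair other than $(j,0)$ has $p+q>j$. So the right side
tends to $H_j$ as $r\to0$. The same $2n$ frequencies serve for all $j$.
\end{proof}

Such limits are preserved by dilations and rigid motions. For the rest of this
section let $m$ be a large integer and $k=m^3$. We work on the disc
\[
 \Omega_k=\{(t,u):(t-k)^2+u^2\le k^2\},
\]
on which $0\le t\le2k$, $|u|\le k$ and $u^2\le2kt$. Fix $t_0\in[1,m]$.

\emph{Step 1: a profile in the normal direction.} Fix a smooth function $\chi$
supported in $(-1,1)$, with $L^2$-norm $1$. The Laguerre functions
\[
 \sqrt2\,e^{-t}\sum_{l=0}^j\binom jl(-4)^l\frac{(t/2)^l}{l!},\qquad j\ge0,
\]
form an orthonormal basis of $L^2(0,\infty)$. They are eigenfunctions of
$v\mapsto-(tv')'+tv$ with eigenvalues $2j+1$. The quadratic form of this
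operator at $\chi(\cdot-t_0)$ is at most $Ct_0$. Hence the projection $P$ of
$\chi(\cdot-t_0)$ onto the functions with $j\le m$ satisfies
\begin{equation}\label{lag}
 \|P-\chi(\cdot-t_0)\|_{(0,\infty)}^2\le\frac{Ct_0}m,\qquad
 P(t)=e^{-t}\sum_{l=0}^mq_l\frac{(t/2)^l}{l!},\qquad
 \sum_l|q_l|\le2\cdot5^m .
\end{equation}
Put $q(z)=\sum_lq_lz^l$.

\emph{Step 2: the function.} Let $L=\beta m^2$ and $n=C_0\beta m^3$. Here $C_0$
and $\beta$ are absolute positive integers, chosen below in this order. Fix a
continuous function $b\ge0$, not identically zero and supported in $[1/4,1/2]$.
Define the Laurent polynomial
\[
 W(w)=\lambda_n\int b(\varphi)
 \Big(\frac{(1+we^{-i\varphi})^2}{4we^{-i\varphi}}\Big)^nd\varphi,\qquad
 \lambda_n^{-1}=\int_{-\pi}^\pi\cos^{2n}(\theta/2)\,d\theta .
\]
At $w=e^{i\theta}$ the fraction equals $\cos^2((\theta-\varphi)/2)$. Hence
$W(e^{i\theta})\to b(\theta)$ uniformly as $m\to\infty$. Also
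$\lambda_n\le C\sqrt n$.

Let $s=s(w)=-i(w-1)/(w+1)$, so that $s(e^{i\theta})=\tan(\theta/2)$ and
$s(0)=i$. The function
\[
 H(w;t,u)=\exp\big(-t(1+is)+tw^L/2+iu(1+s^2)\big)
\]
has the form considered in Lemma \ref{lem:curve}. Let $\Gamma$ be the
positively oriented boundary of $\{|w|\le1,\ |w+1|\ge1/10\}$ and put
\[
 f(t,u)=\int_\Gamma W(w)\,q(w^{-L})\,e^{it_0s}\,H(w;t,u)\,\frac{dw}{iw}.
\]
The only singularity inside $\Gamma$ is a pole at $0$ of order at most
$n+mL+1$. By the residue theorem and Lemma \ref{lem:curve}, $f$ is a limit of
sums of $2(n+mL+1)$ exponentials with real frequencies tending to $0$.

\emph{Step 3: reduction to an arc.} Let $I=[1/8,1]$. On the part of $\Gamma$
outside the arc $e^{iI}$, the fraction in $W$ has modulus at most
$\cos^2(1/16)$; on the small circle it is at most $1/10$. There the remaining
factors of the integrand are bounded by $e^{C\beta m^3}$, since $|w|\ge9/10$
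and $|s|\le20$. We fix $C_0$, independently of $\beta$, so that this part of
the integral is at most $e^{-m}$ on $\Omega_k$.

On the arc expand $q(z^{-1})e^{tz/2}=\sum_{r\in\Z}p_r(t)z^r$ with $z=w^L$. By
\eqref{lag}, $e^{-t}p_0=P$ and $\sum_r|p_r(t)|\le2\cdot5^me^{t/2}$. The arc
contributes $e^{-t}\sum_rp_r(t)\,T_r(t,u)$, where
\[
 T_r(t,u)=\int_IW(e^{i\theta})\,e^{i\psi(\theta)}e^{irL\theta}\,d\theta,\qquad
 \psi=-(t-t_0)s+u(1+s^2).
\]

\emph{Step 4: the terms with $r\ne0$ are negligible.} If $t\ge6m$, the trivial
bound $|T_r|\le C$ shows that they add up to at most $C5^me^{-3m}\le Ce^{-m}$.

If $t\le6m$, then $|u|\le4m^2$. Shift the segment $I$ by $i\tau$ if $r>0$ and
by $-i\tau$ if $r<0$, where $\tau=1/(C_0m)$. On the resulting rectangle
$|\operatorname{Im}\psi|\le Cm$, with $C$ independent of $\beta$. For real
$\theta,\tau'$ we have
\[
 |\cos((\theta+i\tau')/2)|^2=\cos^2(\theta/2)+\sinh^2(\tau'/2).
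\]
So $|W|\le C\sqrt n\,e^{n\tau^2/4}$ on the shifted segment, and
$|W|\le e^{-n/C}$ on the two vertical sides when $m$ is large. Therefore
\[
 |T_r|\le C\sqrt n\,e^{Cm}\big(e^{n\tau^2/4-L\tau}+e^{-n/C}\big),\qquad
 \frac{n\tau^2}4-L\tau=-\frac{3\beta m}{4C_0}.
\]
We fix $\beta$ so that $|T_r|\le e^{-3m}$ for all $r\ne0$ and all large $m$.
Altogether,
\begin{equation}\label{mainterm}
 |f-P\,T_0|\le Ce^{-m}\qquad\text{on }\Omega_k .
\end{equation}

\emph{Step 5: counting.} The derivative of $\theta\mapsto1+\tan^2(\theta/2)$ is
bounded above and below on $I$. By Plancherel's theorem, for every $v\in L^2(I)$
and every $t$, the $L^2(du)$-norm of $\int_Iv\,e^{i\psi}d\theta$ is comparable
to $\|v\|_I$. Consequently
\[
 G(t,u)=\chi(t)\int_Ib(\theta)\,e^{-its+iu(1+s^2)}\,d\theta
\]
is a nonzero element of $L^2(\R^2)$, and it does not depend on $m$ or $t_0$.
The same estimate, together with \eqref{lag}, \eqref{mainterm} and $W\to b$,
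gives
\[
 \|f-G(\cdot-t_0,\cdot)\|_{\Omega_k}\le C\sqrt{t_0/m}+o(1)
 \qquad(m\to\infty),
\]
uniformly in $t_0$.

Hence there are $R\ge1$ and $c_1\in(0,1)$, depending only on $\kappa$, with the
following property. For large $m$ and $R\le t_0\le c_1m$, the function $f$ is
concentrated on the disc of radius $R$ about $(t_0,0)$. By rotating $\Omega_k$
we can move the centre to any point whose distance from the boundary lies in
$[R,c_1m]$. This annulus contains the centres of at least $c_1km/(CR^2)$
disjoint discs of radius $R$. Now $km=m^4$, whereas each function is a limit of
sums with $Cm^3$ terms. Taking $m=\lfloor(M/C)^{1/3}\rfloor$ and applying Lemma
\ref{lem:needle} completes the proof. \qed

\section{Discussion}

In fixed dimension, giving up the frequency grid costs only logarithmic factors
on a polytope. On a ball it costs a power of $M$, because sums with few terms
can concentrate at many different places near a curved boundary.

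Our result is incomplete for curved planar bodies. For the disc we have shown
that near-linear sampling is impossible, but we have not determined the
exponent, which lies in $[4/3,3/2]$. We have also not optimized the logarithmic
factors or the dependence on $d$.

On a general convex body the running time in Theorem \ref{thm:fast} is
polynomial in $1/\eta$, although Corollary \ref{cor:rec} shows that the number
of samples need not depend on $\eta$ at all. It remains open whether a
polylogarithmic dependence is possible on the ball at the optimal power of $M$.

\end{document}
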